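\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\e}{\epsilon}
\newcommand{\ha}{\widehat{a}}
\newcommand{\word}[1]{[\![#1]\!]}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{AGT relations for orthosymplectic quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Alday-Gaiotto-Tachikawa correspondence for conformal linear quivers of alternating gauge groups $SO(2n)$ and $Sp(n-1)$, of any rank and any length. Neighboring groups interact through a square root of the Ext operator. We commute this operator past Hecke operators and use the result to find all the poles of the instanton partition function. It follows that the partition function is a conformal block of twist fields for the $W$--algebra of type $D_n$, up to a factor independent of the Coulomb parameters and masses.
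\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Fix an integer $n \geq 2$, and complex numbers $\e_1,\e_2$ with transcendental ratio and $\im \e_1 > \im \e_2 > 0$. Our final formulas are rational in $\e_1,\e_2$, which may therefore be regarded afterwards as indeterminates. Write:
$$
\e = \e_1+\e_2, \qquad \e_\pm = \frac{\e_1 \pm \e_2}2, \qquad \Lambda = \BZ\e_1+\BZ\e_2, \qquad \theta(u) = \frac{u^2-\e_-^2}{u^2-\e_+^2}
$$
A parameter $a$ is called \textbf{orthogonal} if $a \in \BC^n$ and \textbf{symplectic} if $a \in \BC^{n-1}$. It lies in the Cartan subalgebra of $SO(2n)$ or $Sp(n-1)$, respectively. Instantons for these groups are described by ADHM data on a self-dual vector space, whose weights form a multiset that we call a \textbf{configuration}:
$$
V = \{\pm x_1,\dots,\pm x_k\} \sqcup O
$$
Here $O = \varnothing$ in the orthogonal case, and $O$ is $\varnothing$ or $\{0\}$ in the symplectic case. Set:
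$$
Y_V(u) = \prod_l (a_l^2-u^2) \prod_{x \in V} \theta(u-x), \qquad e(x|V) = \frac{\beta(x)}{Y_V(x+\e_+)}
$$
where $\beta(x) = 2x(2x+\e)$ in the orthogonal case and $\beta(x) = (2x+\e_1)^{-1}(2x+\e_2)^{-1}$ in the symplectic case. Up to constants, the instanton measure of \cite{MW,NS} is given by:
\begin{equation}
\label{eqn:mu}
\mu(\varnothing) = 1, \quad \mu(\{0\}) = \frac 1{2\e_1\e_2 Y_\varnothing(\e_+)}, \quad \mu(V \sqcup \{\pm x\}) = e(x|V)e(-x|V)\mu(V)
\end{equation}

\subsection{} Let $a'$ be a parameter of the type opposite to that of $a$. Objects attached to $a'$ will carry a prime. The Ext complex between an orthogonal and a symplectic instanton is self-dual, so its Euler class has a square root. This is the contribution of a half-bifundamental hypermultiplet (see \cite{HKS,HKS2}):
\begin{equation}
\label{eqn:kernel}
E(V,V') = F_V(a')F_{V'}(a) \prod_{x \in V,\, z \in V'} \frac{x+z+\e_-}{x+z+\e_+}, \qquad F_V(b) = \prod_{x \in V}\prod_l (b_l+x)
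\end{equation}

\begin{definition}
\label{def:ext}
Let $\omega$ be a rational function on configurations of a fixed size, whose denominator divides that of $\mu$. The \textbf{Ext operator} sends $\omega$ to:
\begin{equation}
\label{eqn:ext}
(A\omega)(V') = \frac{\mu'(V')}{k!} \int_{\Gamma^k} \omega(V) E(V,V') \prod_{j=1}^k \frac{-\e}{2\e_1\e_2}\cdot\frac{dx_j}{2\pi i}
\end{equation}
Here $a$ and $V'$ are real and generic. The cycle $\Gamma$ is the real line, together with small positive circles around $z-\e_+$ and small negative circles around $z+\e_+$, for all $z \in V'$.
\end{definition}

The circles implement the customary rule for hypermultiplet poles, which treats $-\e_+$ as if it had positive imaginary part (see e.g. \cite{HKKP}). The integral is evaluated by closing the contours upwards, one after another. To be precise, insert $e^{i\langle \eta,x\rangle}$ into \eqref{eqn:ext}. The result is a distribution in $\eta$, which away from the walls $\sum_{j \in I} \pm \eta_j = 0$ is a finite sum of Jeffrey-Kirwan residues (\cite{BV,JK}). We take this sum in the chamber where $\eta_j > \eta_{j+1}+\dots+\eta_k$ for all $j$, and then set $\eta = 0$. The outcome is a rational function of $a,a',V'$.

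Now let $a^{(0)},\dots,a^{(N+1)}$ be parameters of alternating types. The first and last are masses, and the others are Coulomb parameters. Given sizes $d_1,\dots,d_N$, and $d_0 = 0$, let $\omega_0 = 1$ and let $\omega_{i+1}$ be the result of applying $A$ to the restriction of $\omega_i$ to configurations of size $d_i$. This makes sense by Proposition \ref{prop:words}. The instanton partition function of the quiver is:
\begin{equation}
\label{eqn:z}
Z = \sum_{d_1,\dots,d_N} \omega_{N+1}(\varnothing) \prod_{i=1}^N \left(\lambda_i q_i^{1/2}\right)^{d_i}
\end{equation}
where $\lambda_i = \frac 14$ if $a^{(i)}$ is orthogonal, and $\lambda_i = -4$ if it is symplectic.

\subsection{} Consider free fields with $J_i(z)J_j(w) \sim -\e_1\e_2\delta_{ij}(z-w)^{-2}$. The $W$--algebra $\CW_n$ of type $D_n$ is generated by the Pfaffian current of \cite{LF}:
\begin{equation}
\label{eqn:pfaffian}
P(z) = \big(\e\partial+J_1(z)\big) \cdots \big(\e\partial+J_{n-1}(z)\big) J_n(z)
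\end{equation}
It acts on the Fock module with highest vector $|a\rangle$, on which the zero mode of $J_l$ is $a_l+(n-l)\e$. If $a$ is symplectic, we give $J_n$ modes in $\frac 12+\BZ$. In that case the module is twisted by the automorphism $P \mapsto -P$.

In Section \ref{sec:vertex} we show that, for generic $a,a'$ of opposite types, there is a unique operator $\Phi$ between the (completed) Fock modules with $\langle a'|\Phi|a\rangle = 1$ and:
\begin{equation}
\label{eqn:vertex}
(1-z)^{\frac 12}\, \Phi P(z) = \sqrt{-1}\, z^{\frac 12}\left(1-z^{-1}\right)^{\frac 12} P(z) \Phi
\end{equation}
This is the \textbf{vertex operator} of a twist field at $z=1$, at which $P(z)$ has a singularity of order $\frac 12$. If $L$ denotes the level operator, the associated conformal block is:
\begin{equation}
\label{eqn:block}
B = \big\langle a^{(N+1)} \big| \Phi\, q_N^L\, \Phi \cdots \Phi\, q_1^L\, \Phi \big| a^{(0)} \big\rangle
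\end{equation}
Our main result, whose proof is completed in Section \ref{sec:compare}, is the following.

\begin{theorem}
\label{thm:main}
For all $n \geq 2$ and $N \geq 1$, and for either type of $a^{(0)}$, we have:
$$
Z = \Upsilon \cdot B
$$
where $\Upsilon$ is a power series in $q_1^{1/2},\dots,q_N^{1/2}$ with constant term $1$, whose coefficients do not depend on any of $a^{(0)},\dots,a^{(N+1)}$.
\end{theorem}

The series $\Upsilon$ is a ``spurious factor'' of the kind familiar in AGT relations, and we do not compute it in closed form.

\subsection{} The correspondence of \cite{AGT} is well understood for unitary groups. The pure theory was treated in \cite{MO,SV}, and linear quivers in \cite{AFLT,FL2,Exts,Surf}. In the latter case, bifundamental matter is encoded by the Ext operator of \cite{CO}. The pure theory for simply laced groups was treated in \cite{BFN}, and the use of twisted modules for the remaining groups was proposed in \cite{KMST}.

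The quivers in Theorem \ref{thm:main} are the basic Lagrangian theories obtained from the six-dimensional theory of type $D_n$ (\cite{T}). The closest earlier work is that of Hollands, Keller and Song \cite{HKS}. They proposed that orthosymplectic partition functions are $W$--algebra blocks with twist fields, wrote down the half-bifundamental contribution, and tested the case $n=2$ in low degrees. We know of no earlier proof for quivers with a half-bifundamental, even for $n=2$. The methods used for unitary groups do not apply directly, for two reasons. There is no smooth moduli space with a basis of fixed points, and the denominator of \eqref{eqn:kernel} contributes residues of its own.

\subsection{} In Section \ref{sec:hecke}, we commute $A$ past Hecke operators by moving a contour towards infinity. This adapts the technique of \cite[Section 3]{Surf} to signed shuffle formulas like those of \cite{DL,Y}, and it shows that the denominator of \eqref{eqn:kernel} creates no poles in $Z$. In Section \ref{sec:poles}, we compute the residues at the remaining poles. Section \ref{sec:vertex} does the same for $B$, and Section \ref{sec:compare} shows that these recursions force the two sides to agree.

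Such recursions go back to \cite{Z}. They were used to prove an AGT relation in \cite{FL1}, and were established for unitary gauge theories of any rank in \cite{SB}. Sending parameters at all nodes to infinity at once is an idea which appears for Virasoro blocks in \cite{CCY}.

\section{Hecke operators}
\label{sec:hecke}

\subsection{} The function $Y_V$ is even, and the following identities are immediate:
\begin{equation}
\label{eqn:add}
\frac{E(V \sqcup \{\pm x\},V')}{E(V,V')} = Y'_{V'}(x), \qquad \frac{E(V,V' \sqcup \{\pm z\})}{E(V,V')} = Y_V(z)
\end{equation}
\begin{equation}
\label{eqn:theta}
\frac 1{\theta(u+\e_+)} = \frac{u(u+\e)}{(u+\e_1)(u+\e_2)}, \qquad \Res_{u=-\e_+}\theta(u) = -\frac{\e_1\e_2}{\e}
\end{equation}
The orthogonal and symplectic measures are linked by the following identity, which holds for both assignments of types:
\begin{equation}
\label{eqn:key}
\beta(z-\e_+)\,\beta'(-z)\,\theta(2z-\e_+) = 1
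\end{equation}

A \textbf{seed} is either the function $\sigma = \mu$ or, in the orthogonal case only, the function:
\begin{equation}
\label{eqn:seed}
\sigma(V) = \mu(V) \prod_l a_l \prod_{j=1}^k \theta(x_j)
\end{equation}
The latter has no poles at $x_j = \pm\e_+$, as $\mu$ vanishes there. Seeds arise from the fact that, for a seed $\sigma'$ which depends on $O$:
\begin{equation}
\label{eqn:base}
\mu'(V')E(O,V') = \sigma'(V')F_{V'}(a)
\end{equation}
Given a seed and a function $\varphi$ of $m$ numbers and a configuration, define the \textbf{word}:
\begin{equation}
\label{eqn:word}
\word{\varphi}(V) = \sum_{x_1,\dots,x_m} \varphi(x_1,\dots,x_m|V_m)\, e(x_1|V_1) \cdots e(x_m|V_m)\, \sigma(V_m)
\end{equation}
The sum is over ordered choices of $m$ elements of $V \setminus O$ from distinct pairs, and $V_j = V \setminus \{\pm x_1,\dots,\pm x_j\}$. Thus a word is obtained by applying $m$ Hecke operators to a seed. It is called \textbf{complete} if $m = k$, that is, if $V_m = O$.

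We will use both polynomial coefficients $\varphi$ and \textbf{test functions}, by which we mean Fourier transforms of compactly supported smooth functions. Test functions are entire and decay rapidly on horizontal strips, so for them \eqref{eqn:ext} converges as it stands.

\begin{lemma}
\label{lem:commute}
If $\varphi$ is a test function and $m \geq 1$, then:
\begin{equation}
\label{eqn:commute}
A\word{\varphi}(V') = \sum_{z \in V' \setminus O'} e'(z|V'')\cdot A\word{\varphi(z-\e_+,\cdot)}(V'') + A\word{\psi}(V')
\end{equation}
where $V'' = V' \setminus \{\pm z\}$, the words on the right have length $m-1$, and:
$$
\psi(x_2,\dots,x_m|V_m) = -\frac{\e}{\e_1\e_2} \int_{\im x \gg 0} \varphi(x,x_2,\dots,x_m|V_m)\, e(x|V_1)\, Y'_{V'}(x) \frac{dx}{2\pi i}
$$
The function $\psi$ is a test function, and it is entire in $a,a',V'$.
\end{lemma}

\begin{proof} Integration over $\Gamma^k$ is invariant under signed permutations. Hence the $2k$ choices of $x = x_1$ in \eqref{eqn:word} contribute equally. By \eqref{eqn:add}, the resulting integral in $x$ is the one which defines $\psi$, but taken over $\Gamma$.

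Evaluate the circle integrals in the other variables as residues. Each $y \in V_1$ is then either real or of the form $z \pm \e_+$, with $z \in V'$. None of the latter values is repeated, because the poles of $E$ are simple and the integrand vanishes when $x_i = \pm x_j$. The poles of $e(x|V_1)$ are among the points $\pm a_l-\e_+$, $-\e_{1,2}/2$ and $y-\e_{1,2}$. They all lie below the real line and outside the circles, unless $y = z+\e_+$. In that case they are $z \pm \e_-$, and they cancel against the zeros of the factor $\theta(x-z)$ of $Y'_{V'}(x)$.

It follows that the integral over $\Gamma$ is the integral over a high line, which yields $A\word{\psi}$, plus the residues at $x = z-\e_+$. If $z$ is the element of $O' = \{0\}$, then $a$ is orthogonal and the residue vanishes because $\beta(-\e_+) = 0$. For any other $z$, the constant $-\e/\e_1\e_2$ cancels the residue of $\theta$, and we are left with the factor:
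$$
\frac{\beta(z-\e_+)\,\theta(2z-\e_+)\,Y'_{V''}(z-\e_+)}{Y_{V_1}(z)} E(V_1,V')\mu'(V') = e'(z|V'') E(V_1,V'') \mu'(V'')
$$
The equality follows from \eqref{eqn:mu}, \eqref{eqn:add} and \eqref{eqn:key}. The right-hand side has no poles inside the circles attached to $\pm z$, so \eqref{eqn:commute} follows. The assertions about $\psi$ hold because its line of integration can be raised at will.
\end{proof}

\subsection{}
\label{sub:special}
We will now show that complete words span all words. Let $c = \e$ in the orthogonal case and $c = \e_+$ in the symplectic case. For $j \geq 0$, let $\tau_j(V)$ be the sum of the residues of the odd function $u^{2j+1}(u^2-c^2)Y_V(u)$. It is a polynomial in $a$ and $V$. We have the following Dyson-Schwinger identity, in the spirit of \cite{BPS}:
\begin{equation}
\label{eqn:ds}
\tau_j(V)\sigma(V) = \sum_{x \in V \setminus O} g_j(x)\, e(x|V_1)\, \sigma(V_1), \qquad V_1 = V \setminus \{\pm x\}
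\end{equation}
where $g_j$ is a polynomial which does not depend on $a$ or on $|V|$. Indeed, $\tau_j$ is twice the sum of the residues at the points $u = x-\e_+$, and \eqref{eqn:key} gives:
$$
\mu(V) \Res_{u = x-\e_+} Y_V(u) = -\frac{\e_1\e_2}{\e} \cdot \frac{e(x|V_1)\mu(V_1)}{\beta'(x-\e_+)}
$$
The factor $u(u^2-c^2)$ clears the denominator $\beta'(u)$ in the symplectic case. For the seed \eqref{eqn:seed}, it clears the denominator of $\theta(x) = \theta(u+\e_+)$.

All the $\tau_j$ vanish at $V$ precisely when $(u^2-c^2)Y_V(u)$ is a polynomial. We call such configurations \textbf{special}. Write $x \preceq y$ if $y-x \in \BZ_{\geq 0}\e_1+\BZ_{\geq 0}\e_2$. If $x \in V$ but $x-\e_1,x-\e_2 \notin V$, then $Y_V/Y_\varnothing$ has a pole at $x-\e_+$, of order at least the multiplicity of $x$. If $V$ is special, this forces:
\begin{equation}
\label{eqn:minimal}
x-\e_+ \in \{\pm a_1, \pm a_2, \dots\} \cup \{\pm c\}
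\end{equation}
Every element of $V$ lies at most $|V|$ steps above such an $x$, and $V = -V$. So there are finitely many special configurations of each size, and each of their elements satisfies $w+\e_+ \preceq x \preceq w'-\e_+$ for some $w,w'$ in the set \eqref{eqn:minimal}.

\begin{lemma}
\label{lem:generate}
Over the field $\BC(a)$, any word with polynomial coefficient is a linear combination of complete words with polynomial coefficients.
\end{lemma}

\begin{proof} Fix the seed and $|V| \geq 2$. Consider the span of all words modulo the span of those with $m \geq 1$. By induction on $|V|$, it is enough to show that this quotient is zero. It is a cyclic module over the ring of polynomial functions of $V$, and by \eqref{eqn:ds} it is supported at special configurations.

For generic $a$, these satisfy $-c+\e_+ \preceq x \preceq c-\e_+$, and the two extreme values have multiplicity at most one. There are no such configurations of size $\geq 2$ in the symplectic case. In the orthogonal case, regularity of $Y_V$ at $0$ and $\e_1$ leaves only $V = \{\pm\e_+,\pm\e_-\}$. If $\sigma = \mu$, then \eqref{eqn:ds} also holds without the factor $u^2-c^2$, which excludes this point.

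For the seed \eqref{eqn:seed}, we work in the completion at $(x_1,x_2) = (\e_+,\e_-)$, a point with trivial stabilizer. Let $v = x_1-x_2-\e_2$ and $v' = x_1+x_2-\e_1$. Then $\sigma$ is a unit times $1/v-1/v'$. The completed span of the words with $m=1$ contains each summand $e(x|V_1)\sigma(V_1)$ separately. For $x = x_2$ and $x = -x_2$, these summands are units times $1/v$ and $1/v'$. Hence $\sigma$ lies in this span.
\end{proof}

A coefficient $g(x_1,\dots,x_m|V)$, defined for configurations of all sizes, is called \textbf{tautological} if it is a polynomial in $x_1,\dots,x_m,a,V$ for each size, and depends on $(a,V)$ only through the function $Y_V$.

\begin{proposition}
\label{prop:words}
If $\varphi$ is a test function, then $A\word{\varphi}$ is meromorphic in $a$. If $\varphi$ is a polynomial, then $A\word{\varphi}$ is a finite sum of expressions:
\begin{equation}
\label{eqn:form}
\rho(a) \cdot \word{g \cdot F_{V'_m}(a)}
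\end{equation}
valid for all $a'$ and $V'$. Here $\rho$ is a rational function of $a$ alone, and $g$ is a tautological coefficient for $a'$ which depends polynomially on $a$.
\end{proposition}

\begin{proof} By Lemma \ref{lem:generate}, we may assume that the word is complete. Apply Lemma \ref{lem:commute} until no variables are left, and then use \eqref{eqn:base}. We obtain a sum of terms \eqref{eqn:form} in which $\rho = \sigma(O)$ and $g$ is an iterated integral over high lines. Such a $g$ is entire, and it depends on $(a',V'_m)$ only through $Y'_{V'_m}$. This proves the first assertion.

For the second, multiply $\varphi$ by the average of $e^{i\langle\eta,x\rangle}$ over signed permutations, and read the same formula as an identity of distributions in $\eta$. On our chamber, each $g$ is a finite sum of residues. It is thus a combination of exponential polynomials in $\eta$, with coefficients rational in the other variables. Its polar parts in those variables vanish on the chamber, and hence for all $\eta$. At $\eta = 0$ it is therefore both rational and entire, so it is a polynomial.
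\end{proof}

\section{The poles of the Ext operator}
\label{sec:poles}

\subsection{} Any root $\alpha$ of the gauge group can be written as $\alpha(a) = w'-w$, with $w,w' \in \{\pm a_l\}$. We call it \textbf{long} if $w = -w'$, which happens only in the symplectic case, and \textbf{short} otherwise. For $r,s \geq 1$, consider the \textbf{resonant} hyperplane:
$$
H = \{\delta = 0\}, \qquad \delta = \alpha(a)-r\e_1-s\e_2
$$
The symbol $\Res_H$ will mean multiplication by $\delta$, followed by restriction to $H$. For $a \in H$, let $\Pi$ be the rectangle of $rs$ points $w+\e_+ \preceq x \preceq w'-\e_+$. Set $R = \Pi$ if $\alpha$ is long, and $R = \Pi \sqcup -\Pi$ if $\alpha$ is short. Let $\ha$ be the parameter obtained by replacing $w$ with $w+r\e_1$ and $w'$ with $w'-r\e_1$. Objects attached to $\ha$ will carry a hat. The telescoping product:
$$
\prod_{x \in \Pi} \theta(u-x) = \frac{(u-w-r\e_1)(u-w'+r\e_1)}{(u-w)(u-w')}
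$$
together with \eqref{eqn:add}, shows that:
\begin{equation}
\label{eqn:shift}
Y_{R \sqcup V} = \widehat{Y}_V, \qquad E(R \sqcup V,V') = F_R(a')\widehat{E}(V,V')
\end{equation}
Write $f(y) = \prod_{x \in R}(y+x)$, so that $F_R(b) = \prod_l f(b_l)$.

\begin{proposition}
\label{prop:poles}
For any test function $\varphi$, the only poles of $A\word{\varphi}$ in $a$ are simple poles along resonant hyperplanes, and:
\begin{equation}
\label{eqn:residue}
\Res_H A\word{\varphi} = C_H(a) F_R(a') \cdot \widehat{A}\word{\varphi(x_1,\dots,x_m|R \sqcup \cdot)}
\end{equation}
where the right-hand side is $0$ if $|V_m| < |R|$. The function $C_H$ has the form:
\begin{equation}
\label{eqn:spectator}
C_H(a) = \frac{C_H^\circ}{\prod_l f(a_l+\e_+)f(a_l-\e_+)}
\end{equation}
where the product is over the coordinates not involved in $\alpha$, and $C_H^\circ \neq 0$ depends neither on these coordinates nor on $n$.
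\end{proposition}

\begin{proof} We use induction on $d = |V_m|$. By \eqref{eqn:shift}, the recursion \eqref{eqn:commute} is compatible with \eqref{eqn:residue}. So for a given $d$, the case $m=0$ implies all the others, and we assume $m=0$.

Take a very general point of an irreducible hypersurface $D$ in the space of $a$, with local equation $\delta$. If $D$ is resonant, subtract from $A\word{\varphi}$ the polar term predicted by \eqref{eqn:residue}. Suppose that a pole remains, and let $\Delta(\varphi)$ be its leading coefficient. Formula \eqref{eqn:ds} holds for both $a$ and $\ha$. Combined with the induction hypothesis, it gives $\Delta(\tau_j\varphi) = 0$ for all $j$. As the $\tau_j$ have finitely many common zeros, the Fourier transform of $\Delta$ is a finite sum:
$$
\sum_{x^0 \text{ special}} (\text{polynomial in } \eta)\cdot e^{i\langle\eta,x^0\rangle}
$$
for all $\eta$. This sum is invariant under signed permutations. We may therefore compute each term in a chamber of our choice, after changing the signs of the $x_j^0$ as we please.

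Choose a total order $\geq$ on the additive group $\BC$, for which $\BQ\Lambda$ is convex and $\e_2 \gg \e_1 > 0$. Arrange that $x_j^0 \geq 0$, and take $\eta_j < 0$, for all $j$. A \textbf{diagram hanging from} $w$ is a finite subset of $\{x \preceq w-\e_+\}$ which is upward closed in this set.

\begin{claim}
\label{claim:young}
Consider the residues whose positions tend to $x^0$ as $\delta \to 0$. At each non-zero one, the variables form diagrams hanging from the points $\pm a_l$, except that one extra variable may equal $\e_+$. The exception occurs only if $\sigma$ is \eqref{eqn:seed} and $O' = \{0\}$. Each such residue is obtained by taking simple residues, one variable at a time.
\end{claim}

\begin{proof} As $V'$ is generic, only the denominators of $E$ that come from $O'$ matter. These cancel against $\mu$ unless $\sigma$ is \eqref{eqn:seed}. In that case, at most one variable may be taken on the circle around $\e_+$. The poles $x_j = \pm\e_-$ which this creates cancel against the factor $\theta(x_j)^2$ of $\sigma E$.

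The other variables are integrated over the real line. Write each denominator as $\ell(x)-\text{const}$, where the constant has positive imaginary part for real $a$. The residue at a point vanishes unless $\eta$ is a positive combination of a basis of forms $\ell$ whose denominators vanish there. Since $x_j^0 \geq 0$, a denominator which vanishes at $x^0$ is of one of three kinds: $x_i-x_j-\e_{1,2}$, or $\pm a_l-\e_+-x_j$, or one whose form $\ell$ has non-negative coefficients.

Given a contributing basis, let $I$ be the set of indices that are joined to a form of the second kind by forms of the first kind. Each form in the basis has a non-negative sum of coefficients outside $I$. Since all $\eta_j < 0$, the set $I$ contains all indices. So the basis consists of forms of the first two kinds.

For generic $a$, no denominator of the third kind vanishes at the points defined by such bases. We are thus computing the residues of the instanton integral of a unitary group, with a regular symmetric insertion. The negative orthant is a single chamber for this integral. Its residues are those at tuples of Young diagrams, and they are simple (\cite{Nek}; see \cite[Theorem 1]{FM} for a detailed proof in multiplicative variables).
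\end{proof}

We must now decide which special configurations have the form in Claim \ref{claim:young}. At our point of $D$, there is at most one relation of the form $a_l \pm a_{l'} \in \Lambda$ or $2a_l \in \Lambda$.

Suppose first that no $2a_l$ lies in $\Lambda$. The extra variable cannot occur, because it gives $Y_V$ a double pole at $0$. By \eqref{eqn:minimal}, there are no variables at all, unless $D = H$ for a short root and $V = R \sqcup O$. In that case, exactly one further factor of the integrand vanishes at $\delta = 0$, namely the denominator $\pm x_j-w-\e_+$ at the corner of $\Pi$. So the residue has a simple pole.

Now suppose that $2a_l \in \Lambda$. Write $(i,j)$ for $i\e_1+j\e_2$, and let $w' = (p,h) \geq 0$ be one of $\pm a_l$. By \eqref{eqn:minimal}, there is only one diagram $\nu$, which hangs from $w'$. If $p,h > 0$, let $R$ be the rectangle determined by $w = -w'$ and $w'$, in either type. If $\nu$ is empty and there is no extra variable, the only possible pole is that of $\mu(\{0\})$ at $w' = \e_+$, where $V = R$.

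\begin{claim}
\label{claim:rows}
If $V$ is special and the extra variable occurs, then $p=0$. If $V$ is special, the extra variable does not occur and $\nu \neq \varnothing$, then one of the following holds:
\begin{enumerate}
\item $V = R$ or $V = R \sqcup \{0\}$;
\item $\nu$ is a rectangle with lowest element $c+\e_+$;
\item $a$ is symplectic and $\nu$ is a rectangle containing $\e$, whose lowest element is $0$ if $O = \varnothing$, and $\e_1$ or $\e_2$ if $O = \{0\}$.
\end{enumerate}
\end{claim}

\begin{proof} Draw each $x \in V$ as a unit square centered at $x$. A row of squares $[i,i'] \times [j,j+1]$ gives $Y_V$ poles at $(i,j)$, $(i',j+1)$ and zeros at $(i',j)$, $(i,j+1)$. The extra variable gives a double pole at $0$, while the only zeros at height $0$ supplied by $Y_\varnothing$ and $\pm\nu$ are at $(\pm p,0)$. This proves the first assertion.

For the second, let the row of $\nu$ centered at height $j < h$ run from $i_j$ to $p$, with $i_j = p$ if it is empty. If $j > 0$ and $i_{j+1} < i_j$, there is an uncancelled pole at $(i_{j+1},j+\frac 12)$, which must be $c$. So all rows with $j>0$ have the same length, except that in the orthogonal case we may have $i_{3/2} = 1 < i_{1/2}$.

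If $h \in \BZ$, then at height $0$ there are poles at $\pm i_{1/2}$ and zeros at $\pm p$. Hence $i_{1/2} = -p$, which gives (1), or $i_{1/2} = p$, which gives (2).

If $h \notin \BZ$, let $t = -\frac 12$ if $O = \{0\}$, and $t = \frac 12$ if $O = \varnothing$. The condition at height $\frac 12$ is the inclusion of multisets:
$$
\{i_1,-i_0\} \subset \{i_0,-p,t\}
$$
where $t$ is omitted in the orthogonal case and $i_1$ is omitted if $h = \frac 12$. For non-empty $\nu$, the solutions $(i_0,i_1)$ are $(0,-p)$, $(-t,-p)$, $(-t,-t)$ and $(p,t)$. The first two give (1). The last two give (2) or (3), except when $p = \frac 12$ or $h = \frac 12$, in which case they also give (1).
\end{proof}

At such a residue, any factor which vanishes at $\delta = 0$ but not identically is a multiple of $\delta$. So we find the order of the pole by counting factors.

If the extra variable occurs, then all elements of $\nu$ have negative first coordinate. The only denominator that can vanish is $Y_\varnothing(0)$, which cancels against the factor $\prod_l a_l^2$ of $\sigma E$. In case (2), no denominator vanishes. In case (3) with $O = \varnothing$, the denominators from the pairs $\{0,\e_1\}$ and $\{0,\e_2\}$ cancel against the numerators from $\{0,\e\}$ and $\{\e_1,\e_2\}$. In case (3) with $O = \{0\}$, the denominator from the lowest element cancels against the numerator from $\e$. So none of these cases gives a pole.

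For $V = R$, identify multisets with elements of the group ring of $\BC$, and let $W = \sum_l ([a_l]+[-a_l])$. The order of the pole coming from $\mu$ is the multiplicity of $[0]$ in:
\begin{multline*}
([\e_1]+[\e_2])\,S^\pm V-(1+[\e])\,S^\mp V+[\e_+]VW = \\ = \tfrac 12 [\e_+]V(W+\widehat{W}) \pm \tfrac 12 (1+[\e_1])(1+[\e_2]) \sum_{x \in V} [2x]
\end{multline*}
Here $S^+ = \mathrm{Sym}^2$, $S^- = \wedge^2$, the upper sign is for symplectic $a$, and the equality uses \eqref{eqn:shift}. The multiplicity is $\frac 12 \pm \frac 12$, since $R$ contains $w'-\e_+$ and exactly one of $0,\e_1/2,\e_2/2,\e_+$. Any factors $\theta(x_j)$ leave the order unchanged, as $R$ contains $\e_+$ if and only if it contains $\e_-$. Thus there is a simple pole in the symplectic case, and no pole in the orthogonal case.

If $D = H$ is resonant, the same analysis applies to the right-hand side of \eqref{eqn:residue}. As $\alpha(\ha) = -r\e_1+s\e_2$, it shows that only the configurations $\varnothing$ and $\{0\}$ contribute there. Hence only the terms of $\Delta$ with $V = R$ or $V = R \sqcup \{0\}$ remain.

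For $V = R$, we have found a simple pole, with residue proportional to $\varphi(R)$. The case $\sigma = \mu$, $V' = \varnothing$ of \eqref{eqn:residue} defines $C_H \neq 0$. The general case follows from \eqref{eqn:shift}, because the additional factors are regular at $R$. The coordinates not involved in $\alpha$ enter $\mu$ only through regular factors, and these give \eqref{eqn:spectator}.

For $V = R \sqcup \{0\}$, we must show that the analogous constant is $C_H\,\widehat{\mu}(\{0\})$. Let $V^\circ$ be formed by the variables whose limits are non-zero, and put $y(u) = Y_{V^\circ}(u)$. Then:
$$
\mu(V^\circ \sqcup \{0\}) = \frac{\mu(V^\circ)}{2\e_1\e_2\, y(\e_+)}
$$
If $0 \notin R$, then $y(\e_+)$ tends to $\widehat{Y}_\varnothing(\e_+)$, and we are done. If $0 \in R$, then $R$ is the limit of $V^\circ \sqcup \{0\}$, while $R \sqcup \{0\}$ is the limit of $V^\circ \sqcup \{\pm x\}$ with $x = \delta/2$. Near $\e_+$, the function $y$ has a simple zero at $\e_++\delta/2$ and no other zero or pole. Its derivative there tends to:
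$$
y_1 = \frac{\e\, \widehat{Y}_\varnothing(\e_+)}{\e_1\e_2}
$$
because $y$ tends to $\widehat{Y}_\varnothing/\theta$. Sum over the orbits of the two limit points, noting that the second has a stabilizer of order $2$. Up to a common factor, the contributions are:
$$
\frac 1{2\e_1\e_2\, y(\e_+)} \sim \frac{-1}{\e_1\e_2 y_1 \delta} \quad \text{and} \quad \frac{\e}{2\e_1\e_2} \Res_{x = \delta/2} \frac{\beta(x)\beta(-x)}{y(x+\e_+)y(x-\e_+)} \sim \frac{-\e}{2\e_1^3\e_2^3 y_1^2 \delta}
$$
where the sign of the second accounts for closing the contour downwards. The ratio of the second to the first is $1/(2\e_1\e_2\widehat{Y}_\varnothing(\e_+)) = \widehat{\mu}(\{0\})$. Hence $\Delta = 0$.
\end{proof}

\subsection{} We now collect the properties of $Z$ that will be shared by $B$.

\begin{definition}
\label{def:recursive}
A series $X$ in the $q_i^{1/2}$, with constant term $1$ and coefficients rational in $a^{(0)},\dots,a^{(N+1)}$, is called \textbf{recursive} if the following hold:
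\begin{enumerate}
\item It is invariant under the Weyl group of each $a^{(i)}$.
\item Its only poles are simple poles along resonant hyperplanes $H$ of the $a^{(i)}$ with $1 \leq i \leq N$, and:
$$
\Res_H X = q_i^{|R|/2}\, \rho_H\big(a^{(i)};a^{(i-1)},a^{(i+1)}\big) \cdot X \big|_{a^{(i)} \mapsto \ha^{(i)}}
$$
Here $\rho_H(a;b,b')$ is the product of a polynomial in $b$ and a polynomial in $b'$, with coefficients rational on $H$.
\item Its coefficients stay bounded when the first coordinates of all the $a^{(i)}$ are shifted by the same $t \to \infty$.
\end{enumerate}
\end{definition}

\begin{corollary}
\label{cor:z}
The series $Z$ is recursive, with $\rho^Z_H = \lambda^{|R|}C_H(a)F_R(b)F_R(b')$, where $\lambda \in \{\frac 14,-4\}$ is as in \eqref{eqn:z}.
\end{corollary}

\begin{proof} Property (1) is clear from the integrands. By Proposition \ref{prop:words}, $\omega_i$ is a combination of words \eqref{eqn:form}, with scalar coefficients that do not involve $a^{(i)}$. The only poles of $Z$ which involve $a^{(i)}$ therefore arise when passing from $\omega_i$ to $\omega_{i+1}$.

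Proposition \ref{prop:poles} is an identity of distributions in $\eta$. Deleting coordinates from a vector in the chamber of Definition \ref{def:ext} gives a vector in the corresponding smaller chamber. So the proposition also holds for polynomial coefficients. Substituting $R \sqcup V$ for $V$ in \eqref{eqn:form} gives $F_R(a^{(i-1)})$ times the same word for $\ha^{(i)}$, because $g$ is tautological. This proves (2).

For (3), we show by induction that $\omega_i(V)F_V(a^{(i+1)})$ stays bounded, even if some of the $x_j$ are shifted by $\pm t$. In passing from $i$ to $i+1$, this function is first multiplied by:
$$
\mu'(V') F_{V'}(a^{(i)}) F_{V'}(a^{(i+2)}) \prod_{x,z} \frac{x+z+\e_-}{x+z+\e_+}
$$
The factors which couple two weights are bounded. A shifted variable of $V'$ contributes the degree $4-2(2n-1)+2(2n-3) = 0$ in $t$ in the orthogonal case, and $-4-2(2n-3)+2(2n-1) = 0$ in the symplectic case. An unshifted variable contributes $-4+4$, and the weight $0$ contributes $-2+2$.

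One then takes finitely many residues, at points whose coordinates are constants or $\pm t$ plus constants. Each residue applies a differential operator independent of $t$ to the regular part of the integrand. This does not raise the degree in $t$.
\end{proof}

\section{The vertex operator}
\label{sec:vertex}

\subsection{} We recall some standard facts (\cite{FFr,LF}). The algebra $\CW_n$ is freely generated by fields of spins $2,4,\dots,2n-2,n$. Any fields of these spins will do, as long as their derivative-free parts generate the Weyl invariants in $\BC[J_1,\dots,J_n]$. For each simple root, $\CW_n$ lies in the tensor product of a Virasoro algebra of central charge $1+6\e^2/\e_1\e_2$ with the Heisenberg algebra orthogonal to that root.

The algebra $\CW_2$ is the tensor product of two such Virasoro algebras, and $P$ is proportional to the difference of their currents. Its twisted modules are Virasoro modules on the double cover, with all levels halved (\cite{BDM}). We will also use the case $n=1$, where $P = J_1$.

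Define fields $U_{2j} \in \CW_n$ of spin $2j$ by:
\begin{equation}
\label{eqn:bilocal}
(z-w)^{2n}P(z)P(w) = \sum_{j \geq 0} (z-w)^{2j}\, U_{2j}\left(\frac{z+w}2\right)
\end{equation}
Each $J_l$ occurs at most twice in any term of $U_{2j}$. So for $j<n$, the derivative-free part of $U_{2j}$ is a multiple of the elementary symmetric function $e_j(J_1^2,\dots,J_n^2)$. The multiple is non-zero, as one sees by setting $\e = 0$. Hence $U_2,\dots,U_{2n-2},P$ are free generators.

Let $M(a)$ be the Verma module, twisted if $a$ is symplectic, with the same highest weight as the Fock module. In its PBW basis, the generators act by matrices whose entries are Weyl invariant polynomials in $a$. We also use the analogous right Verma module, and the Gram pairing between the two.

\begin{lemma}
\label{lem:kac}
The inverse Gram matrix has only simple poles, along the resonant hyperplanes. At a general point of $H$, the radical of $M(a)$ is isomorphic to $M(\ha)$ and is generated by a vector $\chi$ of level $|R|/2$. The residue of the inverse Gram matrix is a scalar multiple of the inverse Gram matrix of this submodule.
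\end{lemma}

\begin{proof} Fix a level, and consider the map from $M(a)$ to the Fock module. The coefficient of a product of $j$ oscillators in a PBW monomial has degree in $a$ at most the total spin of the monomial minus $j$. Equality requires $j$ to be at least the length of the monomial. The matrix of leading terms is therefore block triangular. Its diagonal blocks are built from symmetric powers of the linearizations of the generators at $a$.

The Jacobian of the basic invariants is the product of the positive roots, and half-integral modes of $P$ linearize to $\prod_l a_l$ times the modes of $J_n$. So the determinant of our map has leading term $\prod_{\alpha>0}\alpha(a)^{n_\alpha}$ up to a constant, with Weyl invariant exponents.

For a simple root $\alpha$, the map factors through the tensor product $I_\alpha(a)$ of a Fock module and the Virasoro Verma module of weight $(\e^2-\alpha(a)^2)/4\e_1\e_2$. For the long root, this is the twisted Verma module of $\CW_2$. By the same count, the map from $I_\alpha(a)$ to the Fock module has determinant with leading term $\alpha(a)^{n_\alpha}$. Hence $M(a) \to I_\alpha(a)$ is an isomorphism at a general point of any hyperplane $\alpha(a) = \text{const}$. The same holds for right modules.

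Along these hyperplanes, the lemma thus follows from the Kac determinant formula for the Virasoro algebra. By Weyl invariance, it holds along the hyperplanes attached to all roots. These account for the entire degree $2\sum_{\alpha>0} n_\alpha$ of the Gram determinant, so there are no other poles.
\end{proof}

\subsection{} We now regard $\Phi$ as a bilinear form $\langle u|\Phi|v\rangle$ between the right Verma module of $a'$ and $M(a)$. The uniqueness argument below is analogous to that of \cite[Section 4]{Surf}.

\begin{proposition}
\label{prop:vertex}
For all $a,a'$ of opposite types, the solutions of \eqref{eqn:vertex} form a line, spanned by a form with $\langle a'|\Phi|a\rangle = 1$. Its matrix entries are Weyl invariant polynomials in $a$ and $a'$. If $u$ has level $d/2$, then $\langle u|\Phi|a\rangle$ has degree at most $d$ in each $a_l$, and likewise with the two sides exchanged.
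\end{proposition}

\begin{proof} Apply \eqref{eqn:vertex} twice, multiply by $(z-w)^{2n}$, and expand as in \eqref{eqn:bilocal}. We find that $\Phi$ commutes with:
\begin{equation}
\label{eqn:ward}
\sum_{l=0}^j \binom{1/2}{l}(-4)^{-l}(1-y)^{1-2l}\,U_{2j-2l}(y)
\end{equation}
where the coefficients are expanded at $y=0$ to the right of $\Phi$, and at $y=\infty$ to its left. In terms of modes, this relation and \eqref{eqn:vertex} read:
\begin{align*}
\Phi\,(U_{2j,m}-U_{2j,m+1}+\dots) &= (U_{2j,m}-U_{2j,m+1}+\dots)\,\Phi \\
\Phi\,(P_m+\dots) &= \sqrt{-1}\,(P_{m+\frac 12}+\dots)\,\Phi
\end{align*}
On the left-hand sides, the dots stand for modes of index $>m$. On the right-hand sides, they stand for modes of index $\leq m+1$ of the $U_{2i}$ with $i<j$, and for modes of $P$ of index $<m$, respectively.

The relations with $m<0$ remove a creation operator from $v$ and lower the total level. If $v = |a\rangle$, those with $m \geq 0$ remove a creation operator from $u$, up to terms of smaller level or smaller spin. So $\Phi$ is determined by $\langle a'|\Phi|a\rangle$, through polynomial formulas. The degree bound follows from the same recursion, since the eigenvalues of $U_{2j,0}$ and $P_0$ have degree at most $2$ and $1$ in each $a_l$.

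It remains to prove existence. The pairs $(a,a')$ for which a non-zero solution exists form a Zariski closed set $\Sigma_n$. For $n=1$, the relations are linear in the oscillators and commute with each other, so they have a Gaussian solution. For $n=2$, take the Virasoro three-point form on the cover $y^2 = 1-z$, with Verma modules at $y = 1,-1,\infty$. It satisfies \eqref{eqn:vertex}, because $P$ is proportional to $(T(y)-T(-y))/y^2$. By the fusion formula of \cite{FFu}, if $a$ is orthogonal and resonant, then:
\begin{equation}
\label{eqn:fusion}
\langle a'|\Phi|\chi\rangle \text{ is a non-zero multiple of } F_R(a') \qquad (n=2)
\end{equation}

For any $n \geq 2$, let $\Psi$ be the exponential vertex operator of the first boson, at which $J_1(z) \sim \e_+/(z-1)$. Since:
$$
(z-1)^{\frac 12}(\e\partial+J_1) = \Big(\e\partial+J_1-\frac{\e_+}{z-1}\Big)(z-1)^{\frac 12}
$$
we obtain a solution:
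\begin{equation}
\label{eqn:free}
\Phi_n = \Psi \otimes \Phi_{n-1} \qquad \text{when } a_1' = a_1+\e_+
\end{equation}
By induction and Weyl invariance, $\Sigma_n$ contains the hyperplane $a'_{n-1} = a_{n-1}+\e_+$.

Suppose that $a$ is orthogonal, and intersect this hyperplane with $H = \{a_{n-1}-a_n = r\e_1+s\e_2\}$. At a general point of the intersection, $\langle a'|\Phi|\chi\rangle \neq 0$. To see this, specialize further to $a'_l = a_l+\e_+$ for $l \leq n-2$. By the proof of Lemma \ref{lem:kac}, $M(a)$ is the tensor product of $n-2$ Fock modules and a Verma module of $\CW_2$, so \eqref{eqn:fusion} and \eqref{eqn:free} apply. Finally, $a_{n-1}+\e_+ \notin R$.

The restriction of $\Phi$ to the submodule generated by $\chi$ is thus a non-zero solution for $(\ha,a')$. Hence $\Sigma_n$ contains the subspaces:
$$
a'_{n-1}-a_{n-1} = \e_++r\e_1, \qquad a_{n-1}-a_n = -r\e_1+s\e_2
$$
for all $r,s \geq 1$. Their union is Zariski dense. If $a'$ is orthogonal, apply the same argument to the right Verma module and the opposite root.
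\end{proof}

\begin{corollary}
\label{cor:b}
The series $B$ is recursive. Its functions $\rho^B_H$ do not depend on $N$ or $i$.
\end{corollary}

\begin{proof} The block \eqref{eqn:block} is obtained by contracting the forms $\Phi$ with inverse Gram matrices, so (1) is clear. By uniqueness, the restriction of $\Phi$ to the radical is $\langle a'|\Phi|\chi\rangle$ times the normalized form for $\ha$, and likewise for right modules. Together with Lemma \ref{lem:kac}, this gives (2).

For (3), identify the Verma modules with Fock modules. These do not depend on $t$, except that $J_1(z)$ is replaced by $J_1(z)+t/z$. Denote by $P^\circ$, $U^\circ_{2j}$ the fields of $\CW_{n-1}$ built from $J_2,\dots,J_n$. By \eqref{eqn:pfaffian} and \eqref{eqn:bilocal}, as $t \to \infty$:
$$
\frac{P(z)}t \to \frac{P^\circ(z)}z, \qquad \frac{U_{2j}(z)}{t^2} \to \frac{U^\circ_{2j-2}(z)}{z^2}+\text{fields of smaller spin}
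$$
For $j=1$ the limit is a scalar. We subtract from $U_2$ its term in $t^2/z^2$ and divide by $t$. The result tends to a non-zero multiple of $J_1(z)/z$, plus a scalar.

The rescaled generators thus have bounded matrix entries, and their PBW monomials tend to a basis of the Fock module. The subtracted term is the same on both sides of $\Phi$, so it drops out of \eqref{eqn:ward} for $j=1$. Hence the recursion in the proof of Proposition \ref{prop:vertex} has bounded coefficients when written in the rescaled generators. By induction on the level, the matrix entries of $\Phi$ between Fock modules are bounded, and (3) follows.
\end{proof}

\section{Comparing the two sides}
\label{sec:compare}

\subsection{} We first show that a recursive series is essentially determined by its residues.

\begin{lemma}
\label{lem:rigid}
Suppose that $\rho^Z_H = \rho^B_H$ whenever $|R| < d$. Then there is a series $\Upsilon$, independent of the $a^{(i)}$, such that $Z-\Upsilon B$ has no terms of total degree $<d/2$. Its terms of total degree $d/2$ have poles only along hyperplanes with $|R| = d$. For $N=1$, their residues are $\rho^Z_H-\rho^B_H$.
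\end{lemma}

\begin{proof} We construct $\Upsilon$ degree by degree. By property (2), the residues of a lowest term of $Z-\Upsilon B$ vanish along all $H$ with $|R| < d$. If its degree is $<d/2$, its coefficient $G$ is therefore a polynomial. By (3), we have $\sum_i \partial G/\partial a_1^{(i)} = 0$.

As $n \geq 2$, the Weyl group of a single $a^{(i)}$ contains an element which changes the sign of $a_1^{(i)}$. So each summand vanishes separately, and $G$ is constant by (1). We absorb it into $\Upsilon$. The assertions about degree $d/2$ follow from (2) in the same way.
\end{proof}

To prove Theorem \ref{thm:main}, it remains to show that $\rho_H^Z = \rho_H^B$ for all $H$. These functions do not depend on $N$, so we take $N=1$ and call the three parameters $b,a,b'$. We treat all $n$ at once, using the identities:
\begin{equation}
\label{eqn:higgs}
\begin{aligned}
Z_{n+1}\big((y-\e_+,b),(y,a),(y+\e_+,b')\big) &= Z_n(b,a,b') \\
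B_{n+1}\big((y-\e_+,b),(y,a),(y+\e_+,b')\big) &= (1-q)^{-\frac{\e^2}{4\e_1\e_2}} B_n(b,a,b')
\end{aligned}
\end{equation}
which hold for $n \geq 1$. The first holds because the factors involving $y$ cancel in the integrand. The second follows from \eqref{eqn:free}.

\begin{lemma}
\label{lem:low}
We have $Z_n = (1-q)^{\frac{(2n-1)\e^2}{8\e_1\e_2}}B_n$ modulo $q^{3/2}$. In particular, $\rho_H^Z = \rho_H^B$ if $|R| \leq 2$.
\end{lemma}

\begin{proof} For $n=1$, relation \eqref{eqn:vertex} gives, in the orthogonal and symplectic cases respectively:
$$
B_1 = 1-\frac{a^2q}{4\e_1\e_2}+\dots, \qquad B_1 = 1-\frac{2bb'q^{1/2}}{\e_1\e_2}+\frac{(4b^2+\e_1\e_2)(4b'^2+\e_1\e_2)}{8\e_1^2\e_2^2}\,q+\dots
$$
The coefficient of $q$ in $Z_1$ is a sum of two residues. In both cases, one finds $Z_1 = B_1-\e^2q/8\e_1\e_2$ modulo $q^{3/2}$, as required.

Now let $n \geq 2$, and let $G$ be a coefficient of the difference of the two sides. By induction, \eqref{eqn:higgs} and Weyl invariance, $G$ vanishes when $b_1 = y-\e_+$, $b'_1 = y+\e_+$ and $y = \pm a_l$. Changing the sign of one coordinate of $b$, or of $b'$, multiplies the coefficient of $q^{d/2}$ by $(-1)^d$. For $B$, this follows from the automorphism $P \mapsto -P$.

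For the coefficient of $q^{1/2}$, the degree bound in Proposition \ref{prop:vertex} now shows that $G$ is a multiple of $\prod_l b_lb'_l$. So $G = 0$.

For the coefficient of $q$, the same bound shows that $G$ is a bilinear form in the polynomials $\pi(u) = \prod_l(b_l^2-u^2)$ and $\pi'(u) = \prod_l (b_l'^2-u^2)$. The vanishing above means that, for every $l$:
\begin{equation}
\label{eqn:span}
G \in \mathrm{span}\big\{\pi\pi'(a_l+\e_+),\ \pi\pi'(a_l-\e_+)\big\}
\end{equation}
If $n \geq 3$, then $\pi\pi'$ has degree at least $4$ in $u^2$. The four forms attached to two values of $l$ are then independent, so $G = 0$.

If $n=2$ and $a$ is symplectic, each coefficient in \eqref{eqn:span} has at most five simple poles. They lie at $a=0$ and at the four resonant points with $|R| = 2$. Property (3) forces these coefficients to be $O(a^{-6})$, so they vanish.

If $n=2$ and $a$ is orthogonal, put $s_\pm = (a_1 \pm a_2)^2$. The two Virasoro generators of level one form an orthogonal basis, and \eqref{eqn:vertex}, \eqref{eqn:ward} give the coefficient of $q$ in $B_2$ as:
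$$
\sum_\pm \frac{N_\pm(b)N_\pm(b')}{8\e_1\e_2(\e^2-s_\pm)}, \qquad N_\pm(b) = b^2+\frac{3\e^2-3s_\pm-s_\mp}4
$$
Its residue along $a_1-a_2 = \e$ is $-F_R(b)F_R(b')/(16\e\e_1\e_2)$. In $Z_2$, the points $x = a_2+\e_+$ and $x = -a_1+\e_+$ each contribute half of this. The other three hyperplanes are obtained by sign changes. So $G$ has no poles, and it is constant by the proof of Lemma \ref{lem:rigid}. By the vanishing above, $G = 0$.
\end{proof}

\subsection{} The remaining residues are forced by the way resonant hyperplanes intersect.

\begin{proof}[Proof of Theorem \ref{thm:main}] We show that $\rho_H^Z = \rho_H^B$ for all $n$, by induction on $d = |R|$. By Lemma \ref{lem:low}, we may assume $d \geq 3$. Fix $H$ in rank $n$, and add a coordinate $y$ to $a$, so that $H$ also defines a resonant hyperplane in rank $n+1$. Denote the residue functions by $\rho_n$ and $\rho_{n+1}$. For both $Z$ and $B$, formula \eqref{eqn:higgs} gives:
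\begin{equation}
\label{eqn:higgs rho}
\rho_{n+1}\big((y,a);(y-\e_+,b),(y+\e_+,b')\big) = \rho_n(a;b,b')
\end{equation}

Suppose that $r \geq s$, the other case being symmetric. Then $r \geq 2$. Let $y_0 = w+\e_1$, except that we take $y_0 = 0$ if $\alpha$ is long and $r=s=2$. In all cases $f(y_0+\e_+) = 0$. For general $a \in H$, the other resonant hyperplanes through $(y_0,a)$ have the following values of $|R|$:
\begin{itemize}
\item $2(r-1)s$, if $\alpha$ is short;
\item $2(r-1)s$ and $(r-2)s$, if $\alpha$ is long and $r \geq 3$;
\item $2$, if $\alpha$ is long and $r=s=2$.
\end{itemize}
None of these equals $d$. By Lemma \ref{lem:rigid} and the induction hypothesis:
\begin{equation}
\label{eqn:regular}
\rho^Z_{n+1}-\rho^B_{n+1} \text{ is regular at } y = \pm y_0
\end{equation}

Let $m$ be the order of vanishing of $f(y-\e_+)$ at $y_0$. By \eqref{eqn:spectator}, $\rho^Z_{n+1}$ is $F_R(b)F_R(b')$ times a function with a pole of order $m+1$ at $y_0$. Since $\rho^B_{n+1}$ is a product of a polynomial in $b$ and a polynomial in $b'$, \eqref{eqn:regular} shows that its first factor can be normalized to be congruent to $F_R$ modulo $(y-y_0)^{m+1}$.

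Evaluate this factor at $(y-\e_+,b)$, divide by $f(y-\e_+)$, and let $y \to y_0$. The limit is $F_R(b)$. By \eqref{eqn:higgs rho}, either $\rho_n^B = 0$ or the first factor of $\rho^B_n$ is proportional to $F_R(b)$. The same argument at $-y_0$ applies to the second factor. Hence in every rank we have:
$$
\rho_n^Z-\rho_n^B = \gamma_n(a)F_R(b)F_R(b')
$$
for some function $\gamma_n$ on $H$. Now \eqref{eqn:higgs rho} reads:
$$
\gamma_{n+1}(y,a) = \frac{\gamma_n(a)}{f(y+\e_+)f(y-\e_+)}
$$
This is regular at $y_0$ by \eqref{eqn:regular}, so $\gamma_n = 0$. The induction is complete, and the theorem follows from Corollaries \ref{cor:z} and \ref{cor:b} and Lemma \ref{lem:rigid}.
\end{proof}

\end{document}
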